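\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\sph}{\mathbf{S}}
\newcommand{\ep}{\mathcal{E}_p}
\newcommand{\na}{\nabla}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sech}{\operatorname{sech}}

\title{The hedgehog is not always the first singularity of the $p$-energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B65, 58E20}
\keywords{Minimising $p$-harmonic map; hedgehog; equator map; tangent map; optimal regularity}

\begin{document}

\begin{abstract}
We study the least dimension in which a minimiser of the $p$-energy among maps into $\sph^k$ can be singular. For $p=2$ it is known to be the least dimension in which the hedgehog $x/|x|$ is minimising. We prove that the same holds whenever $2\le p<k\le p+3$. In particular, minimisers from $\B^n$ to $\sph^n$ are regular for $p\ge\max\{2,n-3\}$, which answers a question of Mazowiecka and Mi\'skiewicz in every dimension. We then show that the hedgehog does not govern regularity in general: for large $n$ there are singular minimisers from $\B^n$ to $\sph^n$ at exponents for which the equator map is unstable. The same construction gives isolated minimising singularities from $\B^n$ to $\sph^{n-1}$ of any prescribed degree $d\geq 2$, for $n$ large in terms of $d$.
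\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded open set and let $p\ge2$. A map $u\in W^{1,p}(\Omega;\sph^k)$ is a \emph{minimiser} if it has the least $p$-energy
\[
\ep[u]:=\int_\Omega|\na u|^p\,\dd x
\]
among $\sph^k$-valued maps with the same boundary values. By Hardt--Lin~\cite{HL}, a minimiser is locally $C^{1,\alpha}$ outside a relatively closed singular set of codimension at least $\lfloor p\rfloor+1$. For $2\le p<k$ we put
\[
N(p,k):=\text{the least $n$ for which some minimiser into $\sph^k$ has an interior singularity}.
\]
This number is the optimal codimension of the singular sets of minimisers into $\sph^k$.

The hedgehog $x/|x|$ bounds $N(p,k)$ in two ways. First, S.~Li~\cite{SLi}, completing the work in \cite{BCL,CG,HLW} and elsewhere, proved that it is a minimiser from $\B^{k+1}$ to $\sph^k$ for every $1<p<k+1$. Second, for $k\ge n$ it may be viewed as the \emph{equator map} $(x/|x|,0):\B^n\to\sph^k$. This map is minimising if $n-p\ge2\sqrt{n-1}$ and unstable otherwise; see J\"ager--Kaul~\cite{JK} and Hong~\cite{Hong}. Hence
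\begin{equation}\label{N0}
N(p,k)\le N_0(p,k):=\min\big\{k+1,\ \lceil p+2+2\sqrt p\,\rceil\big\}.
\end{equation}
The optimal regularity problem for sphere-valued minimisers asks whether equality holds, that is, whether the hedgehog is always the first singularity to appear.

For $p=2$ the answer is yes. The problem goes back to Schoen--Uhlenbeck~\cite{SU}, was advanced by Okayasu~\cite{Ok} and Lin--Wang~\cite{LW}, and was recently settled by X.~Li~\cite{XLi}. Much less is known for $p>2$. The theorems of Xin--Yang~\cite{XY} and Nakauchi~\cite{Na} require $k\ge p+2$ and never go beyond dimension $\lfloor p\rfloor+4$. Mazowiecka--Mi\'skiewicz~\cite{MM} singled out the open question of whether minimisers from $\B^n$ to $\sph^n$ are regular for $p\in[n-1,n[$, and proved this for $p$ close to $n$. The case $n=3$, which arises in Cosserat elasticity, was treated in part by Gastel~\cite{Ga} and in \cite{MM}, and completed by Mazowiecka--Mi\'skiewicz--Tokarczuk~\cite{MMT}.

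We show that equality holds in \eqref{N0} when $k\le p+3$, and that it fails in general. The first theorem gives the regularity.

\begin{theorem}\label{thm:reg}
Let $2\le p<n$ and $k\ge n-1$, and suppose that
\begin{equation}\label{cond}
(n-p)^2\le4(n-1)\Big(1-\frac pk\Big).
\end{equation}
\begin{enumerate}
\item If $k\ge n$, every minimiser from $\Omega\subset\R^n$ to $\sph^k$ is locally $C^{1,\alpha}$ in $\Omega$.
\item If $k=n-1$, in which case \eqref{cond} means $p=n-2$, the singularities of a minimiser are isolated, and each tangent map at a singularity is $\mathcal Rx/|x|$ for some $\mathcal R\in O(n)$.
\end{enumerate}
\end{theorem}

For $p=2$, part (1) gives the range of \cite{LW}, and part (2) is the classification in dimension four due to Nakajima~\cite{Nj} and Lin--Wang~\cite{LW}.

\begin{corollary}\label{cor:reg}
Let $p\ge2$.
\begin{enumerate}
\item Minimisers from $\Omega\subset\R^n$ to $\sph^k$, $k\ge n$, are regular if $n-p\le4-4/n$. This covers all $p\geq2$ when $n\le5$, and all $p\ge\max\{2,n-3\}$ in every dimension.
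\item If $p<k\le p+3$, then $N(p,k)=k+1$.
\item If $p<k$, then $N(p,k)>\min\big\{k,\ p+2\sqrt{(p-1)(1-p/k)}\big\}$. In particular, $N(p,k)-p$ is comparable to $\sqrt p$ for $k\ge2p$.
\end{enumerate}
\end{corollary}

The second theorem produces new singularities. A map $\psi:\sph^{a-1}\to\sph^{b-1}$ is a \emph{full eigenmap} if its $b$ components are linearly independent spherical harmonics of a common positive degree. The \emph{cone} over a map $\phi$ defined on $\sph^{n-1}$ is $u_\phi(x):=\phi(x/|x|)$.

\begin{theorem}\label{thm:sing}
Let $\psi:\sph^{a-1}\to\sph^{b-1}$ be a full eigenmap, $a\ge2$. There are $\varepsilon\in\,]0,1[$ and $n_0$, depending only on $\psi$, with the following property. Let $n\ge n_0$, $k=n-1+b-a$ and
\begin{equation}\label{range}
(2-\varepsilon)\sqrt n\le n-p\le3\sqrt n .
\end{equation}
Then there is a Lipschitz map $\phi:\sph^{n-1}\to\sph^k$, homotopic to an iterated suspension of $\psi$ and with image spanning $\R^{k+1}$, such that $u_\phi$ is the unique minimiser of $\ep$ on $\B^n$ with boundary values $\phi$.
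\end{theorem}

The point is that \eqref{range} reaches well into the range $n-p<2\sqrt{n-1}$ where the equator map is unstable.

\begin{corollary}\label{cor:sing}
\begin{enumerate}
\item There is $\varepsilon>0$ such that, for all large $n$ and all $p$ satisfying \eqref{range}, some minimiser from $\B^n$ to $\sph^n$ is singular.
\item For every $j\in\mathbb N$ and all sufficiently large $p$, there is $k>p$ with $N(p,k)\le N_0(p,k)-j$.
\item For every $d\ge2$ there is $\varepsilon>0$ such that, for all large $n$ and all $p$ satisfying \eqref{range}, some minimising cone from $\R^n$ to $\sph^{n-1}$ has an isolated singularity of degree $d$.
\end{enumerate}
\end{corollary}

Part (3) shows that the theorem of Brezis--Coron--Lieb~\cite{BCL}, by which singularities of $\mathcal E_2$-minimisers from $\B^3$ to $\sph^2$ have degree $\pm1$, does not extend to all $n$ and $p$.

The proof of Theorem~\ref{thm:reg} follows the scheme of \cite{SU}, which plays the stability inequality against the Bochner formula, as adapted to $p\ne2$ in \cite{Na,Ga,MM,MMT}. As in the mixed Kato inequality of \cite{MM}, we keep track of the direction of $\na|\dd\phi|$ relative to $\dd\phi$. With the test function $|\dd\phi|^\gamma$, $\gamma=(n-1-p)_+/(n-2)$, all gradient terms can then be absorbed, in every dimension.

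The map in Theorem~\ref{thm:sing} is a join of $\psi$ with an identity map, in the sense of Smith~\cite{Sm}; see \cite{Fa} for $p$-harmonic joins. The argument of \cite{JK,Hong}, based on Hardy's inequality, shows that a $p$-harmonic cone is minimising if $|\dd\phi|^2\le(n-p)^2/4$. It cannot work below the threshold of the equator map, so something must be gained. The equator map loses stability because translating it along a constant normal vector leaves its energy density unchanged to first order. For our maps, every constant vector changes the density, and the strict convexity of $|\cdot|^p$ charges for this. We turn this into a global inequality by multiplying the usual weight $|\dd\phi|^{p-2}$ by a factor that depends on the competitor.

We do not determine $N(p,k)$ for all $p$ and $k$, and we do not treat $1<p<2$; see Remark~\ref{rem:open}.

\medskip\noindent{\bf Organisation.}
\S\ref{sec:alg} contains a pointwise inequality, which is used in \S\ref{sec:cones} to bound the dimension of a minimising cone from below. \S\ref{sec:crit} gives a criterion for minimality, and \S\ref{sec:join} constructs maps that satisfy it. The results above are deduced in \S\ref{sec:concl}. The appendix solves the ordinary differential equation used in \S\ref{sec:join}.

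\medskip\noindent{\bf Notation.}
Throughout, $m:=n-1$ and $q:=n-p$. We write $|\cdot|$ for the Hilbert--Schmidt norm and $|\cdot|_{\rm op}$ for the operator norm. For maps on $\sph^m$, the symbols $\na$ and $\dv$ refer to the round metric, and integrals with no domain are taken over $\sph^m$. A Lipschitz map $\phi:\sph^m\to\sph^k$ is \emph{$p$-harmonic} if, in the weak sense,
\begin{equation}\label{EL}
-\dv\big(|\dd\phi|^{p-2}\na\phi\big)=|\dd\phi|^p\phi .
\end{equation}

\section{A lemma on linear algebra}\label{sec:alg}

In this section and the next we assume that $m\ge2$, $k\ge m$ and $2\le p<\min\{k,m+1\}$. We set
\[
\sigma:=\frac{m-p}{m-1}\in\,]-1,1[\,,\qquad\gamma:=\max\{\sigma,0\}.
\]

\begin{lemma}\label{lem:alg}
Let $A:\R^m\to\R^k$ be linear with $|A|=1$, and let $H:\R^m\times\R^m\to\R^k$ be symmetric and bilinear. Write $A_j$ and $H_{ij}$ for their components in an orthonormal basis, and define $v\in\R^m$ by $v_i=\sum_jA_j\cdot H_{ij}$. Suppose that $\operatorname{tr}H=-(p-2)Av$. Then
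\begin{align*}
\mathscr D:={}&|H|^2+(p-2)|v|^2+(2\gamma-2)\big(|v|^2+(p-2)|Av|^2\big)\\
&-\frac{m-1}m\,\frac{\gamma^2}{k-p}\big(k|v|^2+(p-2)|Av|^2\big)\ \ge\ 0 .
\end{align*}
If $m\ge3$ and $\mathscr D=0$, then either $H=0$ or $|Av|=|v|\ne0$.
\end{lemma}

\begin{proof}
If $v=0$, then $\mathscr D=|H|^2$. Otherwise we may assume, by scaling $H$ and rotating, that $v$ is the first basis vector. Put $c=p-2$ and $\vartheta=|A_1|^2\in[0,1]$. Since $\sum_{j\ge2}H_{jj}=-H_{11}-cA_1$,
\begin{align*}
|H|^2&\ge|H_{11}|^2+\frac{|H_{11}+cA_1|^2}{m-1}+2\sum_{j\ge2}|H_{1j}|^2\\
&=\frac m{m-1}\Big|H_{11}+\frac cmA_1\Big|^2+\frac{c^2\vartheta}m+2\sum_{j\ge2}|H_{1j}|^2 .
\end{align*}
We have $\sum_jA_j\cdot H_{1j}=1$ and $\sum_{j\ge2}|A_j|^2=1-\vartheta$. Completing squares therefore gives, for every $r\in\R$,
\[
|H|^2\ge2r\Big(1+\frac{c\vartheta}m\Big)-r^2\Big(\frac{m-1}m\vartheta+\frac{1-\vartheta}2\Big)+\frac{c^2\vartheta}m .
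\]
Take $r=2-\sigma=(m+c)/(m-1)$. The right-hand side is affine in $\vartheta$. It equals $2-\sigma^2/2$ at $\vartheta=0$ and $1+(p-1)(1-\sigma)$ at $\vartheta=1$.

The term subtracted in the definition of $\mathscr D$ vanishes if $p\ge m$. If $p<m$, it is at most $\gamma(1+c\vartheta/m)$, because $(k+c\vartheta)/(k-p)$ decreases in $k$ and $k\ge m$. In both cases, $\mathscr D\ge(1-\vartheta)D_0+\vartheta D_1$ with
\[
D_0=c+\gamma-\frac{\sigma^2}2,\qquad D_1=(p-1)(2\gamma-\sigma)-\gamma\Big(1+\frac cm\Big).
\]
If $p<m$, then $\gamma=\sigma\in\,]0,1[$, so $D_0>0$ and $D_1=\gamma c(1-1/m)\ge0$. If $p\ge m$, then $\gamma=0$ and $\sigma^2\le|\sigma|\le p-m\le c$, so $D_0\ge c/2$ and $D_1\ge0$. Thus $\mathscr D\ge0$. If $m\ge3$, then $D_0>0$ in both cases, so $\mathscr D=0$ forces $\vartheta=1$.
\end{proof}

\section{A lower bound for the dimension of a minimising cone}\label{sec:cones}

\begin{proposition}\label{prop:cone}
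Let $\phi\in C^1(\sph^m;\sph^k)$ be nonconstant, and suppose that $u_\phi$ is a minimiser on $\B^n$. Then
\begin{equation}\label{lower}
q^2\ge4m\Big(1-\frac pk\Big).
\end{equation}
If equality holds, then $k=m$ and $\phi\in O(n)$.
\end{proposition}

\begin{proof}
The map $\phi$ is $p$-harmonic, and it is smooth on the open set $U=\{\rho>0\}$, where $\rho:=|\dd\phi|$. If $p=2$, then $\phi$ is analytic and $U$ has full measure. On $U$ we put
\[
A=\frac{\dd\phi}\rho,\qquad H=\na\dd\phi,\qquad v=\na\rho,
\]
where $H$ is the covariant Hessian. Equation \eqref{EL} says that $\operatorname{tr}H=-(p-2)Av$, so Lemma~\ref{lem:alg} applies. Define
\[
I:=\gamma^2\int_U\rho^{p+2\gamma-4}\big(k|v|^2+(p-2)|Av|^2\big),\qquad Y:=\int\rho^{p+2\gamma-2}>0 .
\]

\smallskip\noindent{\bf Step 1: stability.}
Let $u=u_\phi$, and let $\xi$ be Lipschitz and compactly supported in $\B^n\setminus\{0\}$, with $\xi\cdot u=0$. The second variation along $(u+t\xi)/|u+t\xi|$ gives
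\begin{equation}\label{second}
\int_{\B^n}|\na u|^{p-2}\Big(|\na\xi|^2-|\na u|^2|\xi|^2+(p-2)\frac{\langle\na u,\na\xi\rangle^2}{|\na u|^2}\Big)\dd x\ge0,
\end{equation}
where the last term is read as zero if $\na u=0$. Take $\xi=f\,(\ee-(\ee\cdot u)u)$ for a scalar function $f$, and sum over an orthonormal basis of vectors $\ee\in\R^{k+1}$. Then
\begin{gather*}
\sum|\xi|^2=kf^2,\qquad\sum|\na\xi|^2=k|\na f|^2+2|\na u|^2f^2,\\
\sum\langle\na u,\na\xi\rangle^2=|\dd u(\na f)|^2+|\na u|^4f^2 .
\end{gather*}
Now let $f=f_0(|x|)\,\eta(x/|x|)$. The infimum of $\int_0^1 (f_0')^2r^{q+1}\dd r\big/\int_0^1 f_0^2r^{q-1}\dd r$ over compactly supported $f_0$ is $q^2/4$. Hence, for every Lipschitz $\eta$ on $\sph^m$,
\[
(k-p)\int\rho^p\eta^2\le\int\rho^{p-2}\big(k|\na\eta|^2+(p-2)|A\na\eta|^2\big)+\frac{kq^2}4\int\rho^{p-2}\eta^2 .
\]
Choosing $\eta=\max\{\rho,\delta\}^\gamma$ and letting $\delta\searrow0$, we obtain
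\begin{equation}\label{stab}
(k-p)\int\rho^{p+2\gamma}\le I+\frac{kq^2}4\,Y .
\end{equation}

\smallskip\noindent{\bf Step 2: the Bochner formula.}
Let $G^\circ$ be the trace-free part of the pull-back metric $(\dd\phi)^*\dd\phi$. On $U$,
\[
\tfrac12\Delta\rho^2=|H|^2+\langle\dd\phi,\na\operatorname{tr}H\rangle+|G^\circ|^2-\frac{m-1}m\rho^2(\rho^2-m).
\]
By \eqref{EL}, $\rho^{p-2}\langle\dd\phi,\na\operatorname{tr}H\rangle=\dv\big(\rho^{p-2}(\dd\phi)^*\operatorname{tr}H\big)$. Therefore
\begin{equation}\label{boch}
\dv\Big(\rho^{p-1}\big(v+(p-2)A^*Av\big)\Big)=\rho^{p-2}\Big(|H|^2+(p-2)|v|^2+|G^\circ|^2-\frac{m-1}m\rho^2(\rho^2-m)\Big).
\end{equation}
Multiply by $\chi(\rho)\rho^{2\gamma-2}$, where $\chi$ is smooth, nondecreasing and vanishes near $0$, and integrate by parts. The term containing $\chi'$ has a favourable sign and can be dropped. Since $\mathscr D\ge0$, we may let $\chi$ increase to $1$ on $]0,\infty[$ and use monotone convergence. This gives
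\[
\frac I{k-p}+\frac m{m-1}\int_U\rho^{p+2\gamma-4}\big(\mathscr D+|G^\circ|^2\big)\le\int\rho^{p+2\gamma}-mY .
\]
In particular $I<\infty$. Together with \eqref{stab}, this yields
\begin{equation}\label{deficit}
0\le\frac m{m-1}\int_U\rho^{p+2\gamma-4}\big(\mathscr D+|G^\circ|^2\big)\le\Big(\frac{kq^2}{4(k-p)}-m\Big)Y,
\end{equation}
which proves \eqref{lower}.

\smallskip\noindent{\bf Step 3: equality.}
If $m=2$, then $k\ge3$ and $q\le1$, so $8(1-p/k)\ge8q/3>q^2$ and equality cannot occur. Let $m\ge3$ and assume equality. By \eqref{deficit}, $\mathscr D=0$ and $G^\circ=0$ on $U$. Thus $|Av|^2=|v|^2/m$, and Lemma~\ref{lem:alg} gives $H=0$ on $U$. It follows that $\rho$ is constant on $\sph^m$, and \eqref{boch} gives $\rho^2=m$. So $\phi$ is a totally geodesic isometric immersion, that is, the restriction of a linear isometry.

If $k>m$, take $\xi=f_0(|x|)\ee$ in \eqref{second}, with $\ee$ orthogonal to the image of $\phi$. This gives $q^2\ge4m$, contradicting equality in \eqref{lower}. Hence $k=m$.
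\end{proof}

\section{A criterion for minimality}\label{sec:crit}

For a Lipschitz $p$-harmonic map $\phi:\sph^m\to\sph^k$ we write
\[
V:=|\dd\phi|^2,\qquad w:=V^{\frac p2-1},\qquad M:=\int w,\qquad\dd\nu:=\frac wM\,\dd\mathcal H^m .
\]
Thus $\nu$ is a probability measure. The norm and inner product of $L^2(\nu)$ are denoted by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle_\nu$, and $\bar\eta:=\int\eta\,\dd\nu$. The constant $\varepsilon_0$ below does not depend on $n$, $p$ or $k$.

\begin{proposition}\label{prop:crit}
Given $\Lambda\ge1$, put $\delta=1/(300\Lambda^6)$ and $\varepsilon_0=\delta/(6\Lambda)$. Suppose that $p\ge\max\{4,n/2\}$ and $\sqrt n\le q\le3\sqrt n$. Let $\phi:\sph^m\to\sph^k$ be a Lipschitz $p$-harmonic map such that:
\begin{enumerate}
\item[(H1)] $n/2\le V\le\min\{2n,\ q^2/4+\varepsilon_0n\}$ and $|\dd\phi|_{\rm op}\le\Lambda$ almost everywhere;
\item[(H2)] $n\|\eta-\bar\eta\|^2\le\Lambda\|\na\eta\|^2$ for all $\eta\in W^{1,2}(\sph^m)$;
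\item[(H3)] for every unit vector $\ee\in\R^{k+1}$, the function $Z_\ee:=\sqrt n\,\ee\cdot\phi$ satisfies $\int Z_\ee\tanh Z_\ee\,\dd\nu\ge1/\Lambda$.
\end{enumerate}
Then $u_\phi$ is the unique minimiser of $\ep$ on $\B^n$ with boundary values $\phi$.
\end{proposition}

\begin{proof}
Let $u\in W^{1,p}(\B^n;\sph^k)$ have trace $\phi$. We regard $u$ as a function of $s=-\log|x|\ge0$ and of $x/|x|\in\sph^m$, so that
\[
\ep[u]=\int_0^\infty e^{-qs}\int\big(|\partial_su|^2+|\na u|^2\big)^{\frac p2}\,\dd s .
\]
Put $\xi=u-\phi$. The curve $s\mapsto\xi(s)$ is locally absolutely continuous in $L^2(\nu)$, and $\xi(0)=0$. Define
\begin{gather*}
X(s):=\sqrt n\,\|\xi(s)\|,\qquad\zeta:=\partial_s\xi-\frac q2\xi,\\
E(s):=\int\Big[\big(|\partial_su|^2+|\na u|^2\big)^{\frac p2}-V^{\frac p2}\Big].
\end{gather*}
Steps 1 and 2 show that, for almost every $s$ with $X(s)\le5$,
\begin{equation}\label{slice}
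E(s)\ge\frac{pM}2\Big(q\langle\xi,\zeta\rangle_\nu+\varepsilon_0X^2\Big).
\end{equation}

\smallskip\noindent{\bf Step 1: an inequality with a free weight.}
Let $|h|\le1/2$ and $\tau\ge0$. Young's inequality gives
\[
\tau^{\frac p2}-1\ge\frac p2(1+h)(\tau-1)-g(h),\qquad g(h):=\frac{p-2}2(1+h)^{\frac p{p-2}}-\frac p2(1+h)+1 .
\]
Here $g(0)=g'(0)=0$, and $g''\le4$ on $[-\frac12,\frac12]$ because $p\ge4$. So $g(h)\le2h^2$.

Fix $s$, and let $h$ be any Lipschitz function on $\sph^m$ with $|h|\le1/2$. Apply the last inequality with $\tau=1+D/V$, where
\[
D:=|\partial_su|^2+|\na u|^2-V=|\partial_s\xi|^2+|\na\xi|^2+2\langle\na\phi,\na\xi\rangle .
\]
Since $4V/p\le16$, we get
\[
\frac{2E}{pM}\ge\int\big[(1+h)D-16h^2\big]\dd\nu .
\]
Next, test \eqref{EL} with $(1+h)\xi$. As $|\phi+\xi|=1$, we have $2\phi\cdot\xi=-|\xi|^2$, and so
\[
2\int(1+h)\langle\na\phi,\na\xi\rangle\,\dd\nu=-\int(1+h)V|\xi|^2\dd\nu-2\int\xi\cdot\dd\phi(\na h)\,\dd\nu .
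\]
Finally, $|\partial_s\xi|^2=|\zeta|^2+q\,\xi\cdot\zeta+\frac{q^2}4|\xi|^2$, and
\[
(1+h)|\zeta|^2+hq\,\xi\cdot\zeta\ge-\tfrac12h^2q^2|\xi|^2,\qquad(1+h)\Big(\frac{q^2}4-V\Big)\ge-\tfrac32\varepsilon_0n .
\]
Using $q^2\le9n$ and $X\le5$, we arrive at
\begin{equation}\label{free}
\frac{2E}{pM}\ge q\langle\xi,\zeta\rangle_\nu+\tfrac12\|\na\xi\|^2-2\int\xi\cdot\dd\phi(\na h)\,\dd\nu-130\sup h^2-\tfrac32\varepsilon_0X^2 .
\end{equation}

\smallskip\noindent{\bf Step 2: choice of the weight.}
Write $\sqrt n\,\bar\xi=\bar X\ee$ with $|\ee|=1$ and $0\le\bar X\le X\le5$. Choose
\[
h:=-\delta\bar X\chi,\qquad\chi:=\tanh Z_\ee .
\]
Then $|h|\le\delta\bar X\le1/2$. Testing \eqref{EL} with $\chi\ee$, and using (H1) and (H3), we find
\[
\int\bar\xi\cdot\dd\phi(\na\chi)\,\dd\nu=\frac{\bar X}n\int VZ_\ee\tanh Z_\ee\,\dd\nu\ge\frac{\bar X}{2\Lambda}.
\]
Also $|\dd\phi(\na\chi)|\le\Lambda^2\sqrt n$. By (H2), applied to each component of $\xi$,
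\[
\Big|\int(\xi-\bar\xi)\cdot\dd\phi(\na\chi)\,\dd\nu\Big|\le\Lambda^{\frac52}\|\na\xi\| .
\]
Hence
\[
-2\int\xi\cdot\dd\phi(\na h)\,\dd\nu\ge\frac\delta\Lambda\bar X^2-2\delta\Lambda^{\frac52}\bar X\|\na\xi\|\ge\Big(\frac\delta\Lambda-4\delta^2\Lambda^5\Big)\bar X^2-\tfrac14\|\na\xi\|^2 .
\]
By the choice of $\delta$, we have $134\,\delta^2\Lambda^5\le\delta/(2\Lambda)=3\varepsilon_0$. Thus \eqref{free} gives
\[
\frac{2E}{pM}\ge q\langle\xi,\zeta\rangle_\nu+\tfrac14\|\na\xi\|^2+3\varepsilon_0\bar X^2-\tfrac32\varepsilon_0X^2 .
\]
By (H2), $X^2\le\bar X^2+\Lambda\|\na\xi\|^2$. Since $3\varepsilon_0\Lambda\le1/4$, inequality \eqref{slice} follows.

\smallskip\noindent{\bf Step 3: integration.}
Observe that $2e^{-qs}\langle\xi,\zeta\rangle_\nu=\frac{\dd}{\dd s}\big(e^{-qs}\|\xi\|^2\big)$. So, whenever $X\le5$ on $[0,T]$,
\begin{equation}\label{integrated}
\int_0^Te^{-qs}E\,\dd s\ge\frac{pM}2\Big(\frac q{2n}e^{-qT}X(T)^2+\varepsilon_0\int_0^Te^{-qs}X^2\,\dd s\Big).
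\end{equation}
If $X<5$ for all $s$, we let $T\to\infty$ and obtain $\ep[u]\ge\ep[u_\phi]$, with equality only if $\xi=0$.

Otherwise, let $T$ be the first time at which $X=5$. As $p\ge n/2$, the right-hand side of \eqref{integrated} exceeds $3qMe^{-qT}$. Beyond $T$ we simply discard the energy of $u$:
\[
\int_T^\infty e^{-qs}E\,\dd s\ge-\frac{e^{-qT}}q\int wV\ge-\frac{2n}qMe^{-qT}\ge-2qMe^{-qT}.
\]
Hence $\ep[u]>\ep[u_\phi]$ in this case.
\end{proof}

The equator map violates (H3), since $Z_\ee=0$ for $\ee$ orthogonal to its image.

\section{Joins with the identity}\label{sec:join}

Fix a full eigenmap $\psi:\sph^{a-1}\to\sph^{b-1}$. Then $-\Delta\psi=\lambda\psi$ and $|\dd\psi|^2=\lambda$ for a constant $\lambda\ge a-1\ge1$. In this section and in the appendix,
\[
\sqrt n\le q\le3\sqrt n,\qquad\ell:=m-a,\qquad R:=200\sqrt\lambda,\qquad t_0:=R/\sqrt n .
\]
We take $n$ sufficiently large in terms of $\psi$, and the positive constants $c,C$ depend only on $\psi$.

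\subsection{The ansatz}
Outside two great spheres, of codimensions $a$ and $\ell+1$, the points of $\sph^m$ are
\[
(\tanh t\;\theta,\ \sech t\;\omega),\qquad t\in\,]0,\infty[\,,\quad\theta\in\sph^{a-1},\quad\omega\in\sph^\ell .
\]
In these coordinates the metric is $\sech^2t\,(\dd t^2+\sinh^2t\,\dd\theta^2+\dd\omega^2)$. For a function $y=y(t)$, define
\begin{equation}\label{ansatz}
\phi:=\big(\tanh y\;\psi(\theta),\ \sech y\;\omega\big)\in\sph^k,\qquad k=b+\ell=n-1+b-a .
\end{equation}
With $z:=y'$ and $\Sigma:=\sinh y/\sinh t$, we have
\begin{equation}\label{density}
V=\frac{\cosh^2t}{\cosh^2y}\,W,\qquad W:=\ell+z^2+\lambda\Sigma^2 .
\end{equation}
The $p$-energy of $\phi$ is a constant multiple of
\[
\int_0^\infty W^{\frac p2}\,\cosh^{-p}y\,\cosh^{-\kappa}t\,\sinh^{a-1}t\;\dd t,\qquad\kappa:=m-p\in[0,3\sqrt n].
\]
Setting $\mu:=(p-2)/W$, its Euler--Lagrange equation is
\begin{equation}\label{ode}
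(1+\mu z^2)\,y''=F(t,y,z),
\end{equation}
where
\begin{align*}
F:={}&(p-1)(z^2-1)\tanh y+\kappa(z\tanh t-\tanh y)+(a-1)(\tanh y-z\coth t)\\
&+\lambda\frac{\tanh y}{\sinh^2t}+\lambda\mu z\Sigma^2(\coth t-z\coth y).
\end{align*}
Here $\Sigma^2\coth y=\sinh y\cosh y/\sinh^2t$ is regular at $y=0$.

\begin{lemma}\label{lem:ode}
Equation \eqref{ode} has a solution on $]0,\infty[$ such that $\max\{0,t-2t_0\}\le y\le t$, $|y'|\le C$, and $y>0$ for $t>t_0$.
\end{lemma}

The proof is in the appendix. From now on, $\phi$ is given by \eqref{ansatz} with this $y$. We have $0\le\Sigma\le1$ and $1\le\cosh t/\cosh y\le e^{2t_0}$, so
\begin{equation}\label{Vbound}
\ell\le V\le n+C\sqrt n,\qquad|\dd\phi|_{\rm op}\le C .
\end{equation}
Thus $\phi$ extends to a Lipschitz map on $\sph^m$. Deforming $y$ linearly to $t$ shows that $\phi$ is homotopic to an iterated suspension of $\psi$.

Since $\psi$ and the identity of $\sph^\ell$ are eigenmaps, $\dv(w\na\phi)$ has the form $(\alpha_1(t)\psi,\alpha_2(t)\omega)$. Its part tangent to $\sph^k$ is therefore a multiple of $\partial\phi/\partial y$, and it vanishes by \eqref{ode}. So \eqref{EL} holds off the two great spheres. These have codimension at least two and $\dd\phi$ is bounded, so a cut-off argument shows that $\phi$ is $p$-harmonic on $\sph^m$.

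\subsection{The measure $\nu$}

\begin{lemma}\label{lem:measure}
The map $\phi$ satisfies {\rm(H2)} and {\rm(H3)} with a constant $\Lambda$ that depends only on $\psi$.
\end{lemma}

\begin{proof}
{\bf Step 1: the core.}
Let $K=\{t\le8t_0\}$. On $K$ we have $\cosh^2t=1+O(1/n)$. Hence $V=n+O(1)$ by \eqref{density}, and $c\le w/n^{\frac p2-1}\le C$. Identify $K$ with the product of $\sph^\ell$ and the Euclidean ball of radius $8t_0$ in $\R^a$. The round metric and the product metric agree up to a factor $1+O(1/n)$, so their volume forms are comparable. The first nonzero Neumann eigenvalue of the product is at least $\min\{c/t_0^2,\ell\}\ge cn$. Therefore
\begin{equation}\label{core}
n\int_K|\eta-\eta_K|^2\dd\nu\le C\int_K|\na\eta|^2\dd\nu,
\end{equation}
where $\eta_K$ is the $\nu$-average of $\eta$ over $K$. For the same reason, the set $K'=\{4t_0\le t\le8t_0\}$ satisfies $\nu(K')\ge c\,\nu(K)$.

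\smallskip\noindent{\bf Step 2: proof of (H2).}
Let $f=\tanh y$, a Lipschitz function which is positive on $\{t>t_0\}$. The first $b$ components of \eqref{EL} give
\[
-\dv(w\na f)=w\,(V-\lambda\coth^2t)\,f\ge\frac n2\,wf\qquad\text{on }\{t>t_0\},
\]
because $V\ge\ell$ and $\lambda\coth^2t\le\lambda(1+n/R^2)$ there. As before, this holds weakly across $\{t=\infty\}$. Testing with $\eta^2/f$ shows that $n\|\eta\|^2\le2\|\na\eta\|^2$ whenever $\eta$ vanishes on $\{t\le4t_0\}$.

For general $\eta$, we apply this to the product of $\eta$ with a cut-off that vanishes for $t\le4t_0$, equals $1$ off $K$, and has gradient at most $C\sqrt n$. We obtain
\begin{equation}\label{tail}
n\|\eta\|^2\le C\|\na\eta\|^2+Cn\int_K\eta^2\dd\nu .
\end{equation}
Applying \eqref{tail} to $\eta-\eta_K$ and using \eqref{core} proves (H2), as $\|\eta-\bar\eta\|\le\|\eta-\eta_K\|$. Taking $\eta=1$ in \eqref{tail} gives $\nu(K)\ge c$, and hence $\nu(K')\ge c$.

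\smallskip\noindent{\bf Step 3: proof of (H3).}
Write $\ee=(\ee',\ee'')\in\R^b\times\R^{\ell+1}$, so that
\[
Z_\ee=\sqrt n\tanh y\;\ee'\cdot\psi(\theta)+\sqrt n\,\sech y\;\ee''\cdot\omega .
\]
On $K'$ we have $2t_0\le y\le8t_0$, so both $\sqrt n\tanh y$ and $\sech y$ lie in $[c,C]$. Fix such a $t$, and let $\mathbb E$ denote the average over $(\theta,\omega)$. Since $\psi$ is full, $\mathbb E(\ee'\cdot\psi)^2\ge c|\ee'|^2$. Moreover,
\[
\mathbb E\,\omega=0,\qquad\mathbb E(\ee''\cdot\omega)^2=\frac{|\ee''|^2}{\ell+1},\qquad\mathbb E(\ee''\cdot\omega)^4\le\frac3{\ell^2}.
\]
Hence $\mathbb EZ_\ee^2\ge c$ and $\mathbb EZ_\ee^4\le C$. By the Paley--Zygmund inequality, $|Z_\ee|\ge c$ with probability at least $c$, so $\mathbb E[Z_\ee\tanh Z_\ee]\ge c$. The density of $\nu$ depends only on $t$, the function $Z_\ee\tanh Z_\ee$ is nonnegative, and $\nu(K')\ge c$. This proves (H3).
\end{proof}

\section{Conclusion}\label{sec:concl}

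\subsection{Regularity}
We use the dimension reduction theorem of Hardt--Lin~\cite[Theorem~4.5]{HL}. Suppose that every minimising tangent map from $\R^i$ to $\sph^k$ is constant for all $i\le j$. Then minimisers are regular in dimensions at most $j$, and have isolated singularities in dimension $j+1$. The hypothesis always holds for $j=\lfloor p\rfloor$.

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Condition \eqref{cond} forces $p<k$. The function $j\mapsto(j-p)^2/(j-1)$ is increasing for $j>p$, so \eqref{cond} holds with $n$ replaced by any integer $j\in\,]p,n]$.

We argue by induction on such $j$. Assume that all minimising tangent maps are constant in dimensions less than $j$. A minimising tangent map on $\R^j$ then has isolated singularities, so it is the cone over a $C^1$ map $\phi:\sph^{j-1}\to\sph^k$. If $\phi$ is nonconstant, Proposition~\ref{prop:cone} applies in dimension $j$, and equality must hold in \eqref{lower}. Hence $k=j-1$ and $\phi\in O(j)$. This is impossible for $j\le k$, which proves (1). If $k=n-1$, the induction runs up to $j=n-1$, and the step $j=n$ gives (2).
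\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reg}]
Minimisers are regular for $p\ge n$ by \cite{HL}, so let $p<n\le k$. Then $1-p/k\ge(n-p)/n$, and \eqref{cond} follows from $n-p\le4-4/n$. This gives (1). If $k\le p+3$, then (1) applies to every $n\le k$, so $N(p,k)\ge k+1$. The reverse inequality is the theorem of \cite{SLi}. For (3), note that \eqref{cond} follows from $(n-p)^2\le4(p-1)(1-p/k)$, and use \eqref{N0} for the upper bound.
\end{proof}

\subsection{Singular minimisers}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
Let $\phi$ be the map of \S\ref{sec:join}. Choose $\Lambda=\Lambda(\psi)\ge1$ so that Lemma~\ref{lem:measure} holds and $|\dd\phi|_{\rm op}\le\Lambda$. This constant is valid for all large $n$ and all $q\in[\sqrt n,3\sqrt n]$. Let $\varepsilon_0$ be given by Proposition~\ref{prop:crit}, and put $\varepsilon=\varepsilon_0/2$.

Under \eqref{range} we have $q^2/4\ge(1-\varepsilon)n$. So for large $n$, \eqref{Vbound} gives
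\[
\frac n2\le V\le(1+\varepsilon)n\le\frac{q^2}4+\varepsilon_0n .
\]
Thus (H1) holds, and Proposition~\ref{prop:crit} shows that $u_\phi$ is the unique minimiser. By (H3), the image of $\phi$ spans $\R^{k+1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sing}]
For (1), apply Theorem~\ref{thm:sing} to the full quadratic eigenmap
\[
\psi(z_1,z_2)=\big(|z_1|^2-|z_2|^2,\ \sqrt2\,z_1z_2,\ \sqrt2\,z_1\bar z_2\big)
\]
from $\sph^3\subset\mathbb C^2$ to $\sph^4$. Here $b-a=1$, so $k=n$. For (3), take $\psi(z)=z^d$ on $\sph^1$, so that $k=n-1$. The cone is Lipschitz away from the origin.

For (2), let $\psi:\sph^2\to\sph^{2d}$ be given by a suitably normalised orthogonal basis of the spherical harmonics of degree $d$, where $2d-2\ge j$. Put $n=\lceil p+(2-\varepsilon/2)\sqrt p\,\rceil$ and $k=n+2d-3$. For large $p$, condition \eqref{range} holds, and so $N(p,k)\le n$. On the other hand, $k+1\le p+2\sqrt p$ for large $p$, so $N_0(p,k)=k+1=n+2d-2$.
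\end{proof}

\begin{remark}\label{rem:open}
\rm For large $n$, all minimisers from $\B^n$ to $\sph^n$ are regular if $n-p\le4-4/n$, and some are singular if $n-p=(2-\varepsilon)\sqrt n$. We have not located the transition between the two. In particular, we do not know whether $N(p,k)\ge\min\{k+1,\,p+c\sqrt p\}$ for an absolute constant $c>0$.
\end{remark}

\section*{Appendix: Proof of Lemma~\ref{lem:ode}}

We use the method of lower and upper solutions. For $0\le y\le t$ and large $n$,
\begin{equation}\label{elem}
\mu\le2,\qquad\Sigma\le1,\qquad\Sigma^2\coth y\le\coth t,\qquad\Sigma^2\coth t\le\coth^2t\,\tanh y .
\end{equation}
Consequently,
\begin{equation}\label{growth}
|F|\le C\,(n\tanh t+\coth t)(1+z^2).
\end{equation}

\smallskip\noindent{\bf Step 1: barriers.}
The function $y=t$ is an upper solution, since $F(t,t,1)=(\lambda-a+1)/(\sinh t\cosh t)\ge0$. Define a $C^1$ function $\underline y$ by
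\[
\underline y=0\quad\text{on }]0,t_0],\qquad\underline y'=1-\frac{\sinh^2t_0}{\sinh^2t}\quad\text{on }[t_0,\infty[\,.
\]
It is convex, positive for $t>t_0$, and satisfies $0\le t-\underline y\le t_0+e^{-t_0}\sinh t_0\le2t_0$.

We claim that $\underline y$ is a lower solution. On $]0,t_0[$ this is clear, as $F(t,0,0)=0$. Let $t>t_0$, and write $y=\underline y$ and $z=\underline y'\in[0,1]$. By \eqref{elem} and $\coth y\ge\coth t$, the first, third and fifth terms of $F$ add up to at most
\[
\Big(-(p-1)+(a-1)+2\lambda\coth^2t\Big)(1-z)\tanh y\le-\frac n4(1-z)\tanh y\le-\frac{R^2}4\,\frac{\tanh y}{\sinh^2t}.
\]
Here we used $\coth^2t\le1+n/R^2$. The second term of $F$ is at most
\[
\kappa(t-y)\sech^2y\le6R\,\sech^2y\le12R\,\sech^2t .
\]
Including the fourth term, we find
\[
F\le-\frac{R^2}8\,\frac{\tanh y}{\sinh^2t}+\frac{12R}{\cosh^2t}.
\]
For $t\ge4t_0$ we have $y\ge t/2$, so $\tanh y\ge\frac12\tanh t$. Since $R\ge200$, this gives $F\le0\le y''$. For $t_0<t\le4t_0$ we have $y''=2(1-z)\coth t\ge c\sqrt n\ge12R\ge F$. In both cases $(1+\mu z^2)y''\ge F$, as claimed.

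\smallskip\noindent{\bf Step 2: existence.}
By \eqref{growth}, equation \eqref{ode} satisfies Nagumo's condition of at most quadratic growth in $y'$ on every compact subinterval of $]0,\infty[$. Nagumo's theorem \cite[Chapter~II]{DH} then gives a solution between $\underline y$ and $t$ on each interval $[1/j,j]$. It also bounds, on any fixed compact interval, the derivative of every solution lying between these barriers. A diagonal subsequence converges to a solution on $]0,\infty[$ with $\underline y\le y\le t$.

\smallskip\noindent{\bf Step 3: the derivative bound.}
Wherever $|z|\le\sqrt n$, we have $\mu\ge1/4$, and \eqref{growth} gives $|z'|\le C(n\tanh t+\coth t)$. Let $t\le4t_0$. Since $y$ takes values in $[0,2t]$ on $[t,2t]$, this interval contains a point at which $|z|\le2$. The integral of $n\tanh+\coth$ over the interval is at most $C$. By continuity, $|z|\le C$ on $]0,4t_0]$ for large $n$.

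Now let $t\ge4t_0$, so that $\tanh y\ge\frac12\tanh t$. At a point where $|z|\ge2$, \eqref{elem} gives
\begin{align*}
F&\ge z^2\Big(\frac n2\tanh y-\kappa\tanh t-4\lambda\coth t\Big)\\
&\ge z^2\tanh y\,\Big(\frac n2-6\sqrt n-8\lambda\Big(1+\frac n{R^2}\Big)\Big)>0 .
\end{align*}
So $z'>0$ at all such points. If $z\ge2$ at some $t\ge4t_0$, then $z\ge2$ from there on, which contradicts $y\le t$. Hence $\min\{z(4t_0),-2\}\le z<2$ on $[4t_0,\infty[$, and the proof is complete. \qed

\end{document}
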